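\documentclass{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{threshold_theorem}{Superideal Threshold Theorem}
\newtheorem*{embedding_theorem}{Embedding Theorem}
\newtheorem*{obstruction_theorem}{Obstruction Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\def\Z{\mathbb Z}
\def\H{\mathbb H}
\def\E{\mathbb E}
\def\S{\mathcal S}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\K{\mathcal K}
\def\M{\mathcal M}
\def\Q{\mathcal Q}
\def\Square{\square}

\title{Small cancellation groups and random groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
With overwhelming probability, a random group at density $0<D<1/2$ contains quasiconvex
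subgroups commensurable with the superideal reflection groups $\Delta(m,d)$ and
$\Square(m,d)$ for \emph{every} $m\ge 50/D$. The order of magnitude $1/D$ is optimal for the
simplex groups in dimension $d\ge 3$ and the cube groups in dimension $d\ge 4$. More
generally, every group with sufficiently strong uniform small cancellation virtually embeds in
a random group. It follows that random groups at all these densities are incoherent and have
unsolvable subgroup membership problem.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Random groups contain surface groups, by Calegari--Walker \cite{CWalker}, and fundamental groups
of hyperbolic 3-manifolds with geodesic boundary, by Calegari--Wilton \cite{CWilton}.
Calegari \cite{Calegari} extended both results to the \emph{superideal reflection groups}
$\Delta(m,d)$ and $\Square(m,d)$. These are the Coxeter groups whose diagram is a path on $d+1$
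nodes, with labels $m,3,\dots,3$ and $m,3,\dots,3,4$ respectively. He showed that for each $d$, a
random group contains a finite index subgroup of \emph{some} member of each family.

In that construction $m$ grows with the length of the relators, so for $d\ge3$ it does not place
any given commensurability class in a random group. Calegari and Wilton remark in the introduction of
\cite{CWilton} that a fixed class is probably too much to hope for.

We show that at positive density $D$ the class can be prescribed, and we determine which $m$ occur,
up to a constant factor and with the exception of the family $\Square(m,3)$. The threshold is of order
$1/D$, whatever the dimension and the number of generators. The existence proof uses only the small
cancellation of the reflection groups, and it applies to any complex whose pieces are short enough.

\medskip

The method differs from the matching of subwords in \cite{CWalker,CWilton,Calegari}. We start with the
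complex we want to embed, and look for a labeling of its universal cover by words. The labeling must be
periodic, each polygon must read a relator, and no geodesic may be shortened much. We cut the complex
into tree-like \emph{layers}, and label these one at a time, using a periodic form of the Lov\'asz local lemma.
Subgroup separability keeps the labeling periodic from one layer to the next. Passing to a cover in which
the pieces of a hierarchy are far apart, and treating them in order, is an idea borrowed from
Agol \cite{Agol}.

\section{Statements of the main theorems}\label{section:statement}

Fix $k\ge 2$ and $0<D<1/2$. A random group at density $D$ is
$G=\langle x_1,\dots,x_k \mid r_1,r_2,\dots\rangle$, with $\lfloor(2k-1)^{Dn}\rfloor$ independent
uniformly random cyclically reduced relators of length $n$. In the few relators model the number of relators
is fixed instead. \emph{With overwhelming probability} means with probability tending to $1$ as $n\to\infty$.
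A group \emph{virtually embeds} in $G$ if one of its finite index subgroups is isomorphic to a subgroup of $G$.

\begin{threshold_theorem}
There is an absolute constant $c>0$ such that for each fixed $k$, $D$ and $d\ge 2$, the following hold with
overwhelming probability.
\begin{enumerate}
\item For all $m\ge 50/D$ simultaneously, $\Delta(m,d)$ and $\Square(m,d)$ virtually embed in $G$,
with quasiconvex image.
\item For $7\le m<c/D$, the group $\Delta(m,d)$ does not virtually embed in $G$ if $d\ge 3$, and
$\Square(m,d)$ does not if $d\ge 4$.
\end{enumerate}
In the few relators model, (2) holds for $7\le m<c'n/\log n$, where $c'>0$ depends only on $k$.
\end{threshold_theorem}

Part (2) needs $d\ge3$, since for $d=2$ all these groups are virtually surface groups. The last
assertion shows that $m$ must indeed grow in the few relators case of \cite{Calegari}.

The two parts come from more general theorems. A \emph{polygonal complex} is a connected
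2-complex whose 2-cells, or \emph{polygons}, are attached along immersed edge loops. A \emph{piece} is a
path which occurs along the boundaries of polygons in two ways, differing in the polygon, the position or
the direction.

\begin{embedding_theorem}
Fix $k$, $D$ and positive integers $\nu,q$. With overwhelming probability, the following holds simultaneously for all
finite polygonal complexes $Y$ whose vertices have valence at most $\nu$ and whose pieces have at most
$q$ edges. Suppose that either
\begin{enumerate}
\item[(a)] all polygons of $Y$ have the same number $m\ge 50q/D$ of sides; or
\item[(b)] every polygon of $Y$ has at least $(50/D)^2q$ sides.
\end{enumerate}
Then $\pi_1(Y)$ virtually embeds in $G$, with quasiconvex image.
\end{embedding_theorem}

\begin{obstruction_theorem}
There is an absolute constant $c_0>0$ with the following property. Let $G$ have a finite presentation whose relators have
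length $n$ and whose pieces have length at most $p$, and let $m\ge 7$. If $\Delta(m,d)$ with $d\ge 3$, or
$\Square(m,d)$ with $d\ge4$, virtually embeds in $G$, then $m\ge c_0n/p$. If $\Square(m,3)$ virtually embeds in $G$, then
$p/n$ is bounded below by a positive constant depending on $m$.
\end{obstruction_theorem}

Quasiconvexity is not assumed in the Obstruction Theorem.

\begin{example}\label{example:superideal}
For $m\ge 7$, the groups $\Delta(m,d)$ and $\Square(m,d)$ preserve tilings of $\H^d$ by superideal simplices and cubes.
They act properly and cocompactly on the dual 2-complex $\S$; see \cite{Calegari}. This complex is simply connected and
made of $m$-gons. Its vertex links are the 1-skeleta of the $d$-simplex and of the $d$-dimensional cross-polytope
respectively, so its pieces are single edges. By Selberg's lemma a finite index subgroup acts freely, and (a) gives part (1) of
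the Threshold Theorem.

With overwhelming probability, pieces in a random group have length at most $3Dn$, and $O(\log n)$ in the few relators
model \cite{Gromov93,Invitation}. So the Obstruction Theorem gives the rest.
\end{example}

\begin{example}
The Embedding Theorem also applies to the following groups.
\begin{itemize}
\item Any group with a finite $C'(D/50)$ presentation whose relators have equal length and are not proper powers.
\item Any finitely generated Coxeter group whose finite exponents $m_{st}$ are all equal and at least $25/D$, or are all at least
$1250/D^2$. Here $Y$ is a quotient of the Davis complex.
\item Any torsion-free uniform lattice in a Fuchsian building whose chambers have at least $50/D$ sides.
\end{itemize}
\end{example}

\begin{corollary}
At every density $0<D<1/2$, with overwhelming probability a random group is incoherent, and has a finitely generated
subgroup with unsolvable membership problem.
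\end{corollary}

\begin{proof}
Let $Q$ be a finitely presented incoherent group with unsolvable word problem. The construction of Rips \cite{Rips} gives
a surjection $H\to Q$ whose kernel is generated by two letters. Each relator of $H$ is a fixed word followed by a long positive word
in these letters. Choose the long words to have length $L$, with no subword of length $O(\log L)$ repeated. For large $L$ the
presentation satisfies (b).

The membership problem for the kernel is unsolvable. The preimage of a finitely generated, infinitely presented subgroup of $Q$ is
finitely generated and infinitely presented. Both properties pass to finite index subgroups of $H$, and from there to $G$.
\end{proof}

For $D<1/6$ random groups are virtually special \cite{OW,Agol}. In that range incoherence was already known, by
Kielak--Kropholler--Wilkes \cite{KKW} for $k=2$, and as a consequence of Fisher--Linton--S\'anchez-Peralta \cite{FLS} in general.
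That approach is unavailable for $D>1/4$, where random groups have property (T) by Oppenheim \cite{Oppenheim}.

We leave three questions open. We do not find the best constant in place of $50$. For $\Square(m,3)$ we show that each $m\ge7$ is
excluded at small enough density, but not that the threshold has order $1/D$. In the few relators model we do not close the gap
between $n/\log n$ and the values of $m$ found in \cite{Calegari}.

\medskip

We use the following known results.
\begin{enumerate}
\item[(F1)] (Ollivier \cite{Ollivier,Invitation}.) With overwhelming probability, a word of length $L$ that is trivial in $G$ bounds a
diagram with at most $2L/((1-2D)n)$ faces. Moreover the Cayley graph of $G$ is hyperbolic with constant $O(n)$.
\item[(F2)] (Wise \cite{Wise}, Agol \cite{Agol}, Haglund--Wise \cite{HW}.) The fundamental group of a finite $C'(1/6)$ complex is
hyperbolic, and its quasiconvex subgroups are separable. (Identifying all the vertices gives a $C'(1/6)$ presentation having this group as a free factor.)
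\item[(F3)] (Greendlinger's lemma; see McCammond--Wise \cite[Theorem 9.4]{MW}.) A reduced disk diagram over a $C'(1/6)$ complex which has
no spurs is a point, or a single face, or has two faces each of which lies on the boundary along one arc whose complement is at most three pieces.
\end{enumerate}

\section{Templates}\label{section:templates}

\subsection{Tight immersions}\label{subsection:tight}

In this subsection $Y$ is a polygonal complex with edges of length $1$. Its polygons have perimeter $n$ and its pieces have length at
most $p<n/12$. Let $X$ be its universal cover. Distances and convexity refer to 1-skeleta.

An \emph{immersion} $Z\to Y$ is a combinatorial map which is locally injective on the 1-skeleton. A \emph{polygonal path} is a path in $Z$,
possibly a single vertex, together with a lift of its image to the boundary of a polygon of $Y$. It is \emph{filled} if this lift comes from a
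polygon of $Z$ along which the path runs. The immersion is \emph{$b$-tight} if every unfilled polygonal path has length at most $b$.

The first lemma is a form of the standard ``no missing shells'' criterion.

\begin{lemma}\label{lemma:convex}
If $Z$ is connected and $Z\to X$ is $b$-tight with $b\le n/4$, then the 1-skeleton of $Z$ embeds as a convex subgraph. A polygon not in the
image of $Z$ meets this image, if at all, in an arc of length at most $b$.
\end{lemma}

\begin{proof}
For the first assertion it suffices to show that any geodesic $\gamma$ between the images of vertices $x,y\in Z$ lifts to a path from $x$ to $y$.
Take a counterexample, a path $\sigma$ from $x$ to $y$, and a disk diagram between $\sigma$ and $\gamma$. Minimize the area and then the perimeter.
The diagram is reduced and is not a point. It has no spurs, since $Z$ is immersed and a spur could be removed.

By (F3), some face has a boundary arc of length greater than $3n/4$ consisting of one subpath of $\gamma$ and one of $\sigma$: if there
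are two faces to choose from, take one whose arc has at most one of $x,y$ in its interior. The subpath of $\gamma$ has length at most $n/2$,
so the subpath of $\sigma$ is filled. Pushing $\sigma$ across the filling polygon reduces the area, a contradiction.

A single polygon is $p$-tight, hence embedded and convex. The second assertion follows, since an intersection of convex subgraphs is connected.
\end{proof}

Given an immersion $Z_0\to Y$, call a maximal unfilled polygonal path an \emph{open arc}.

\begin{lemma}\label{lemma:attach}
Attach copies of polygons of $Y$ to $Z_0$ along open arcs, using every open arc exactly once. Suppose that the \emph{gaps}, that is, the boundary
segments of the new polygons complementary to these arcs, are longer than $3p$. Then folding the 1-skeleton affects only the first and last $p$
edges of each gap, and the folded complex $Z\to Y$ is $2p$-tight.
\end{lemma}

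\begin{proof}
Open arcs are maximal, so no gap folds into $Z_0$. Each open arc is used once, so the common initial path of two gaps at a vertex is a piece.
Folding therefore creates trees of depth at most $p$ hanging from $Z_0$, joined by the middles of the gaps.

A polygonal path which meets $Z_0$ is filled, by uniqueness of path lifting. An unfilled one overlaps each new polygon in pieces, so it cannot
cross the middle of a gap. It is therefore a union of at most two paths leading away from $Z_0$. Each lies in one gap, and so has length at most $p$.
\end{proof}

Suppose $Z\subset X$ is a geodesic or a connected $2p$-tight subcomplex. The \emph{star} of $Z$ is its union with all polygons that meet it. Each polygon
not in $Z$ contributes at most one open arc, of length at most $n/2$. By the two lemmas, the star is convex and $2p$-tight. Two of its new polygons
overlap only within distance $p$ of their open arcs.

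\subsection{Subdividing}

From now until the end of Section~\ref{section:labeling}, put
$$p=\lfloor Dn/23\rfloor$$
and take $n$ large. \emph{Bounded} means bounded independently of $n$ and of the complex.

\begin{definition}
A \emph{template} with parameter $N$ is a finite polygonal complex with integer edge lengths such that:
\begin{enumerate}
\item every polygon has perimeter $n$, and every edge lies in a polygon;
\item pieces have length at most $p$, and edges have length between $3$ and $p$;
\item vertices have valence at most $3$; and
\item every ball of radius $n$ in the universal cover has at most $N$ vertices.
\end{enumerate}
\end{definition}

Subdividing a template into \emph{unit edges} puts it in the setting of Section~\ref{subsection:tight}.

\begin{proposition}\label{proposition:template}
There is $N=N(D,\nu,q)$ such that for large $n$ and every $Y$ as in the Embedding Theorem, some finite index subgroup of $\pi_1(Y)$ is the
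fundamental group of a template with parameter $N$.
\end{proposition}

\begin{proof}
We first arrange that every edge lies in a polygon and all links are connected. For an edge in no polygon, attach a polygon whose other sides are new.
To join two components of a link, add a new edge at the vertex. For each of the two components, attach a polygon having the new edge and an edge
from that component as consecutive sides, all its other sides being new. These moves preserve $\pi_1$ and the hypotheses, with a larger $\nu$.
By (F2) we may also pass to a finite cover in which closed polygons embed.

Put $\lambda=D/24$. Give all edges the same even length $\ell\in[\lambda n/3q,\lambda n/q]$, chosen below. Replace each vertex by a bounded tree of
valence at most $3$ with edges of length $4$, attaching the old edges at distinct leaves. Every edge still lies in a polygon, since the links were connected.
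Pieces have length at most $\lambda n+O(1)\le p$. A polygon $P$ with $m_P$ original sides has even perimeter $L_P=m_P\ell+O(m_P)$.
We choose $\ell$ and even integers $j=j_P\ge2$ so that
\begin{equation}\label{equation:slack}
j\lambda n/3\le jn-L_P\le j\lambda n .
\end{equation}
In case (a), let $j$ be the largest even integer at most $\lambda m/q$, and let $\ell$ be an even integer nearest to $(1-\lambda/2)jn/m$.
Then $jn-L_P=j(\lambda n/2+O(1))$. In case (b), take $\ell$ as large as allowed, and let $j$ be the least even integer with $(1-\lambda/2)jn\ge L_P$.
Then $j\ge L_P/n\ge 4/\lambda$, and $j\lambda n/2\le jn-L_P\le j\lambda n/2+2n$. So \eqref{equation:slack} holds in both cases.

Choose nearly equal integers $c_1,\dots,c_{j-1}$ with sum $(jn-L_P)/2$. They lie between $\lambda n/7$ and $p$. Cut $P$ by $j-1$ parallel chords,
the $i$th having length $c_i$ and cutting off a boundary arc of length $in-2(c_1+\dots+c_{i-1})-c_i$. Take these arcs to be concentric, up to rounding.
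The result is $j$ polygons of perimeter $n$. The only new pieces are the chords.

Boundedly many polygons run over each edge, because a path of $q+1$ original edges lies in at most one. So each edge carries boundedly many
endpoints of chords. Rotating both ends of a chord in the same direction preserves the perimeters. By doing this to one chord at a time, through
a distance at most $\sqrt n$, we keep each endpoint at distance at least $3$ from all other vertices. Condition (4) holds because the original edges and the chords
have length at least a fixed multiple of $n$.
\end{proof}

\section{Periodic points}\label{section:periodic}

Let a group $\Phi$ act freely and cocompactly on a locally finite tree $T$. Suppose each vertex has a finite set of \emph{states}, equivariantly.
The next lemma is due to Bowen \cite[Section 2]{Bowen}.

\begin{lemma}\label{lemma:bowen}
Suppose given an equivariant family of probability measures $\pi_v$ on the states at each vertex $v$, and $\pi_{uv}$ on the pairs of states at each edge $uv$,
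such that $\pi_{uv}$ has marginals $\pi_u$ and $\pi_v$. Then one can assign states to the vertices of a finite cover of $T/\Phi$ so that
adjacent pairs lie in the supports of the $\pi_{uv}$. If the measures are rational, the states in the fiber over $v$ can be distributed exactly as $\pi_v$.
\end{lemma}

\begin{proof}
The marginal conditions are rational linear equations, so they have a rational solution with the same supports. Let $M$ be a common denominator.
Take $M\pi_v(\xi)$ copies of $v$ in state $\xi$. Over each edge $uv$, choose a matching which joins $M\pi_{uv}(\xi,\xi')$ vertices in state $\xi$ to vertices in state $\xi'$.
\end{proof}

The cover need not be connected. Each component gives an assignment on $T$ invariant under a finite index subgroup of $\Phi$. We call such an assignment \emph{periodic}.

\begin{lemma}[Periodic local lemma]\label{lemma:local}
For every $r$ there is $\eta>0$ with the following property. Suppose $T$ has valence at most $3$. Let $(\xi_v)$ be a random assignment of states with
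$\Phi$-invariant law, such that
\begin{enumerate}
\item given $\xi_v$, the restrictions to the components of $T-v$ are independent; and
\item $\xi_v$ and $\xi_w$ are independent whenever $v$ and $w$ are at least $r$ edges apart.
\end{enumerate}
Let $B_v$ be an equivariant family of sets of states, each of probability at most $\eta$. Then there is a periodic assignment which avoids every $B_v$,
and in which each adjacent pair of states has positive probability.
\end{lemma}

It is essential that $\eta$ does not depend on the number of states. The usual local lemma does not apply, since $\xi_v$ may be determined by the
distant states taken together. Its applications to subshifts, such as \cite{ABT}, also do not give periodic points. Our contraction argument is
similar in spirit to the robust reconstruction estimates of Janson--Mossel \cite{JM}.

\begin{proof}
Let $\psi_v$ be the indicator of $\xi_v\notin B_v$. A \emph{message system} $h$ is an equivariant family of functions $h_{uv}(\xi_v)\ge0$, one for each oriented
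edge. Put $\|h\|=\max_{uv}\E|h_{uv}|$, and define
$$F(h)_{uv}=c_{uv}\,\E\Big[\psi_u\prod_{w\sim u,\,w\ne v}h_{wu}(\xi_u)\,\Big|\,\xi_v\Big],$$
where the constant $c_{uv}$ makes the mean $1$. Let $\M$ be the set of systems with $0\le h\le2$ and $\|h-1\|\le\epsilon$. We take
$\eta\ll\epsilon\ll1$. Implicit constants in this proof depend only on $r$. We will find a fixed point of $F$ in $\M$.

Let $h\in\M$. By (1), we have $F^{2r}(h)_{uv}=Z/\E Z$ with $Z=\E[\prod_i g_i\mid\xi_v]$. There are $O(1)$ factors $g_i$. They are the $\psi_w$ for $w$
on the side of $u$ within distance $2r$ of $v$, and the messages arriving from outside at those $w$ at distance exactly $2r$. Each $g_i$ depends on the
state of one vertex $w_i$, takes values in $[0,2]$, and has $\E|g_i-1|\le\epsilon$. Thus $\E|Z-1|=O(\epsilon)$. The same estimate shows that the
intermediate normalizations are defined. By (2), each message factor is independent of $\xi_v$. Bounding the $\psi_w$ by $1$ therefore gives
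$Z\le1+O(\epsilon)$ pointwise, so that $F^{2r}(h)\le2$.

Let $h'\in\M$ be another system, with corresponding $g_i'$ and $Z'$. Then $Z-Z'$ is a sum over message factors $i$ of terms
$$\E\Big[(g_i-g_i')\prod_{j\ne i}\tilde g_j\,\Big|\,\xi_v\Big],\qquad \tilde g_j\in\{g_j,g_j'\}.$$
If $w_j$ is at distance at least $r$ from $w_i$, then (2) gives
$\E\big(|g_i-g_i'|\,|\tilde g_j-1|\big)\le\epsilon\|h-h'\|$. So we may replace all such $\tilde g_j$ by $1$, at a cost of $O(\epsilon\|h-h'\|)$ in $L^1$.
The remaining vertices $w_j$ are separated from $v$ by the midpoint of $[v,w_i]$. By (1) and (2), the remaining conditional expectation is constant. Hence
$$Z-Z'=a+\theta,\qquad a=O(\|h-h'\|)\text{ a constant},\qquad \E|\theta|=O(\epsilon\|h-h'\|).$$
Writing $z=\E Z$ and $z'=\E Z'$, we obtain
$$z\,(Z/z-Z'/z')=a\,(1-Z'/z')+\theta-(\E\theta)\,Z'/z',$$
which has $L^1$ norm $O(\epsilon\|h-h'\|)$.

So for small $\epsilon$, the map $F^{2r}$ contracts distances on $\M$ by a factor $1/2$. Since $\|F^{2r}(1)-1\|=O(\eta)$, it preserves $\M$. Let $h$ be
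its fixed point. Both $1$ and $F(1)$ lie in $\M$, so their orbits under $F^{2r}$ both converge to $h$. By continuity $F(h)=h$.

Let $\pi_v$ be the law of $\xi_v$, reweighted by $\psi_v\prod_{w\sim v}h_{wv}$. Let $\pi_{uv}$ be the law of $(\xi_u,\xi_v)$, reweighted by
$$\psi_u\psi_v\prod_{w\sim u,\,w\ne v}h_{wu}\prod_{w\sim v,\,w\ne u}h_{wv}.$$
These weights have mean $1+O(\epsilon)$, so they can be normalized. The equation $F(h)=h$ says that $\pi_{uv}$ has marginals $\pi_u$ and $\pi_v$.
Now apply Lemma~\ref{lemma:bowen}.
\end{proof}

\section{Layers}\label{section:layers}

Let $Y$ be a template, with universal cover $X$ and fundamental group $H$.

\begin{definition}
A \emph{layer} is a triple $(U,\Gamma,\Phi)$. Here $U\subset X$ is a convex, simply connected union of polygons, $\Phi\le H$ acts cocompactly on $U$, and
$\Gamma$ is a $\Phi$-invariant set of edges of $U$. We require:
\begin{enumerate}
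\item[(L1)] every polygon of $X$ with an edge in $\Gamma$ lies in $U$;
\item[(L2)] in each polygon of $U$, the edges not in $\Gamma$ have total length at most $14p$; and
\item[(L3)] each polygon of $U$ has a boundary arc longer than $2p$ made of \emph{private} edges, meaning edges that lie neither in $\Gamma$ nor in any other polygon of $U$.
\end{enumerate}
\end{definition}

By (L1), relabeling $\Gamma$ affects only the polygons of $U$. By (L2), most of each of these polygons is available for relabeling. By (L3), $U$ collapses to a tree.

\begin{proposition}\label{proposition:layers}
There are finitely many layers such that the $H$-translates of their sets $\Gamma$ cover the edges of $X$.
\end{proposition}

\begin{proof}
We work with unit edges. We will cut a finite cover of the 1-skeleton so that the remaining arcs can be assembled in pairs into polygons.

\emph{Step 1: cuts on a line.} Put $g=5p$, $\sigma=n-2g+2$ and $\epsilon=2/\sigma$. Define a probability measure $\tau$ on $\{1,\dots,\sigma-1\}$ by
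$$\tau(a)=\tau(\sigma-a)=\epsilon(1-\epsilon)^{a-1}\qquad(1\le a\le3p),$$
with the remaining mass divided equally between $\lfloor\sigma/2\rfloor$ and $\lceil\sigma/2\rceil$. This is possible because $6p\epsilon<1$. Then $\tau$ is rational and
symmetric about $\sigma/2$, so its mean is $1/\epsilon$.

Cut the edges of a line according to the stationary renewal process with increments $\tau$. On any $3p$ consecutive edges, the cuts are independent with probability $\epsilon$.
Indeed, the increments and the position of the first cut have the geometric probabilities in that range. For an interval $I$, let $\rho_I$ be the density of the
renewal law on $I$ with respect to independent cuts. Thus $\rho_I=1$ when $|I|\le3p$.

\emph{Step 2: cuts on a tree.} Let $T$ be the universal cover of the 1-skeleton of $Y$. The boundaries of polygons lift to \emph{lines} in $T$, any two of which
overlap in at most $p$ edges. For a finite subtree $S$, let $w_S$ be the law of independent cuts on $S$, weighted by $\prod_L\rho_{L\cap S}$, the product being over lines.

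Let $c\subset S$ be a vertex, or the intersection of $S$ with a line. Let $e$ be an edge outside $c$ which ends at a point of $S$ farthest from $c$. We claim that the
marginal of $w_S$ on $S-e$ is $w_{S-e}$. Suppose a line through $e$ travels toward $c$ for $s$ steps. It then runs along $c$ for at most $p$ steps, and moves away from $c$
for at most $s$ steps before leaving $S$. So its factor is $1$ unless $s>p$. At most one line has $s>p$, and the claim follows by summing its factor over the state of $e$.

Apply the claim repeatedly, with $c$ a vertex. It shows that each $w_S$ is a probability measure. It also shows that the measure on the union of the balls of radius $n$
about two adjacent vertices has as marginals the measures on the two balls. Taking $c$ in a line shows that the marginal on each line is the renewal law.

By Lemma~\ref{lemma:bowen}, there is a finite cover of the 1-skeleton, of some degree $M$, with a set of cut edges realizing these laws exactly. Let $Z_0$ be this cover with the open cut edges
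removed. Every edge of the template has a lift to $Z_0$, since it has positive probability of containing no cut.

\emph{Step 3: pairing.} Number the unit edges of a polygon $P$ of $Y$ by $\Z/n$. An open arc of $Z_0$ along $P$ has \emph{type} $(i,a)$ if it lies between consecutive cuts at positions $i$ and $i+a$.
There are exactly $M\epsilon\tau(a)$ arcs of this type. The map
$$(i,a)\mapsto(i+a+g-1,\ \sigma-a)$$
is an involution without fixed points, and it preserves this number. Pair the open arcs accordingly. The two arcs of a pair occupy disjoint parts of $\partial P$, separated by two gaps
of length exactly $g$. Attach a copy of $P$ along each pair, and fold.

By Lemma~\ref{lemma:attach} we get a finite $2p$-tight complex. By Lemma~\ref{lemma:convex}, the universal cover $U$ of each component embeds convexly in $X$. Let $\Phi$ be its deck group,
and let $\Gamma$ consist of the template edges of $U$ lying entirely over $Z_0$. Every polygonal path meeting $Z_0$ is filled, which gives (L1). Template edges have length at most $p$,
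so those meeting a given gap have total length at most $7p$. This gives (L2). The middle $3p$ unit edges of a gap are not folded, which gives (L3).
\end{proof}

\section{Labeling templates}\label{section:labeling}

By Proposition~\ref{proposition:template}, it remains to embed the fundamental groups of all templates with a fixed parameter $N$. Implicit constants now depend on $k$, $D$ and $N$.

By (F1) and the local-to-global principle \cite[Chapter 3, Theorem 1.4]{CDP}, there is $K=K(D)\ge1$ with the following property. In the Cayley graph of $G$, a path all of whose subpaths of length at most $Kn$ are
$(1,2n)$-quasigeodesics is a quasigeodesic, with uniform constants. In this section $\gamma$ denotes a geodesic edge path in $X$ of length at most $Kn$, and $C_\gamma$ denotes its star.
The star has boundedly many cells, and boundedly many stars contain any given vertex.

\subsection{Densities}

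By (F2), we may replace $Y$ by a finite cover of large injectivity radius. We can then color its polygons greedily, with boundedly many colors, so that the polygons of each $C_\gamma$ have distinct colors.
Divide the relators in advance into nearly equal classes, one for each color. Give each polygon of $Y$ a base vertex and an orientation.

At each vertex of $Y$, assign distinct letters $x_i^{\pm1}$ to the outgoing edges. Let $A_e$ be the set of reduced words of length $|e|$ which begin with the letter of $e$ and end with the inverse of the letter
of $\bar e$. Then $|A_e|\asymp(2k-1)^{|e|}$. A \emph{labeling} chooses a word in $A_e$ for each edge, compatibly with reversal. In any labeling, reduced paths read reduced words. All integrals and
densities below refer to the uniform probability measure on labelings.

For a polygon $P$ of $X$, the set $A_P=\prod_{e\subset P}A_e$ is a set of cyclically reduced words of length $n$. Call a word in $A_P$ \emph{valid} if it is a relator of the color of $P$.

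\begin{lemma}\label{lemma:density}
With overwhelming probability, for every template there is an equivariant family of probability densities $f_P$ on the sets $A_P$ such that:
\begin{enumerate}
\item the marginal of $f_P$ on any set of edges of total length at most $22p$ is uniform;
\item $f_P=O(1/n)$ on invalid words; and
\item on a valid word, $f_P$ is $O((2k-1)^{(1-D)n})$ times the number of relators of the color of $P$ equal to that word.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a set $E$ of edges of $P$ \emph{small} if its total length is at most $22p$. Consider the number of relators of a given color that lie in $A_P$ and have prescribed labels on a small set.
It is binomial, with mean at least a constant times $(2k-1)^{Dn/23}$. There are only exponentially many such counts, over all possible shapes of $P$. By Chernoff's inequality, they are all within a factor
$1\pm1/n$ of their means.

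Let $\phi$ be the density of the empirical distribution of these relators on $A_P$, and let $\phi_E$ be its marginal on $E$. Then $\phi_E=1+O(1/n)$ for small $E$. We remove the error using the
Efron--Stein decomposition \cite{ES}. Put
$$\phi^{E}=\sum_{E'\subset E}(-1)^{|E-E'|}\phi_{E'},\qquad h=\sum_{E\ne\emptyset\text{ small}}\phi^E .$$
Then $\theta:=\max|h|=O(1/n)$. The marginal of $\phi^{E'}$ on $E$ is $\phi^{E'}$ if $E'\subset E$, and is $0$ otherwise. So $\phi-h$ has marginal $1$ on every small set. Take $f_P=(\phi-h+\theta)/(1+\theta)$.
\end{proof}

We allow invalid words in order to make the marginals exactly uniform. The local lemma will eliminate them.

\subsection{Shortcuts are rare}

For a finite 2-complex $W$ with unit edges, put
$$\dim W=\#\{\text{edges}\}-(1-D)\,n\,\#\{\text{faces}\}.$$
A labeling of $C_\gamma$ is \emph{short} if all its polygons are valid, and the word along $\gamma$ has length less than $|\gamma|-n$ in $G$.

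\begin{lemma}\label{lemma:short}
With overwhelming probability, for every template and every $\gamma$,
$$\int 1_{\mathrm{short}}\prod_{P\subset C_\gamma}f_P=O\big((2k-1)^{-n/4}\big).$$
\end{lemma}

The proof is a relative form of Ollivier's count of diagrams \cite{Ollivier,Invitation}. That count was extended to nonplanar complexes by Odrzyg\'o\'zd\'z \cite{Odrzygozdz}.

\begin{proof}
Write $C=C_\gamma$, subdivided into unit edges. By Lemma~\ref{lemma:density}(3), it suffices to show that at most $(2k-1)^{\dim C-n/4}$ assignments of relators to the polygons of $C$ give short labelings.
Here relators are distinguished by their indices.

Given such an assignment, take a diagram between $\gamma$ and a geodesic word $\omega$ of length less than $|\gamma|-n$. By (F1) we may take it to have boundedly many faces. Glue it to $C$ along $\gamma$.
Whenever two faces carry the same relator and run over a common edge at the same position of that relator, identify the two faces and their boundaries. No two polygons of $C$ are identified, since their colors differ.

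The image of the diagram is a mod $2$ chain. Let $\F$ be the set of its faces that do not come from $C$. Let $W$ be the union of $\F$ and the image of $C$. We claim that
\begin{equation}\label{equation:drop}
\dim W\le\dim C-n/2 .
\end{equation}
The boundary of $\F$ is the image of $\gamma_1+\omega$, where $\gamma_1$ is $\gamma$ plus the boundaries of some polygons of $C$. The support of $\gamma_1$ connects the ends of $\gamma$, so it has at least $|\gamma|$ edges.
Suppose the image of $C$ has $t$ fewer edges than $C$. Then the mod $2$ image of $\gamma_1$ has at least $|\gamma|-2t$ edges.

Let $u$ be the number of edges of $W$ outside the image of $C$. Apart from edges of $\omega$, each of these is traversed at least twice by $\F$, and each edge of the mod $2$ image of $\gamma_1$ at least once. Thus
$n|\F|\ge2u+|\gamma|-2t-|\omega|$, and
$$\dim W-\dim C=u-t-(1-D)n|\F|\le(D-\tfrac12)n|\F|-\tfrac12(|\gamma|-|\omega|).$$
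This proves \eqref{equation:drop}.

Now forget the labels, but remember the base points and orientations of the faces, and which faces carry the same relator. The pair $(C,\gamma)$ has boundedly many vertices of valence other than two, and so does the diagram, whose only possible spurs are at the ends of $\gamma$.
So there are only polynomially many possibilities, in $n$, for these data. They determine $W$.

Fix one possibility. Suppose $W$ involves $s$ relators, with multiplicities $M_1\ge\dots\ge M_s$. Order the pairs (relator, position) lexicographically. Let $\kappa_i$ be the number of positions of the $i$th relator
which share an edge of $W$ with an earlier pair. By construction, the pairs occurring at any one edge are distinct. Hence
$$n\,\#\{\text{faces}\}-\#\{\text{edges}\}\le\sum_iM_i\kappa_i .$$
Put $\delta_j=\sum_{i\le j}(Dn-\kappa_i)$ and $M_{s+1}=0$. Summation by parts gives
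\begin{equation}\label{equation:abel}
\dim W\ge\sum_j(M_j-M_{j+1})\,\delta_j .
\end{equation}

At each position counted by $\kappa_i$, the letter is determined by earlier letters. So the expected number of ways to choose the first $j$ relators consistently is $O((2k-1)^{\delta_j})$. Let $M$ be a bound for the number of faces of $W$.
If some $\delta_j<-n/8M$, there are no consistent choices, except with exponentially small probability. Otherwise \eqref{equation:drop} and \eqref{equation:abel} give
$$\delta_s\le\dim W+n/8\le\dim C-3n/8 .$$
By Markov's inequality there are then at most $(2k-1)^{\dim C-5n/16}$ choices, except with exponentially small probability. Summing over the polynomially many possibilities finishes the proof.
\end{proof}

From now on we fix relators satisfying (F1) and Lemmas~\ref{lemma:density} and~\ref{lemma:short}. The rest of the proof is deterministic in the relators, and applies to every template with parameter $N$.

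\subsection{A random labeling of one layer}\label{subsection:onelayer}

Let $(U,\Gamma,\Phi)$ be a layer. Suppose that some edges of $\Gamma$ are designated \emph{new}, and some polygons of $U$ are designated \emph{active}. Suppose that in each active polygon the edges in $\Gamma$ are new,
and the other edges already have labels. We regard $f_P$, for active $P$, as a function of the new labels. By (L2) and Lemma~\ref{lemma:density}(1), it is a probability density whose marginal is uniform on any set of edges
of total length at most $8p$.

Delete one private edge from each polygon of $U$. What remains of the 1-skeleton is a tree $T$, and each polygon becomes a path in $T$. Call a finite subtree $S\subset T$ \emph{closed} if each active path either lies in $S$ or meets
it in length at most $2p$.

The union of a finite subtree $S_0$ with all active paths that meet it is closed. Indeed, any other active path meets this union in at most two segments leading away from $S_0$, and each of them is a piece.

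\begin{lemma}\label{lemma:marginal}
Let $S$ and $S'$ be disjoint closed subtrees, where $S'$ may be empty. Let $\Q$ be a finite set of active polygons which includes all those lying in $S$ or $S'$. Then integrating $\prod_{P\in\Q}f_P$ over the new labels
outside $S\cup S'$ gives
$$\prod_{P\subset S}f_P\prod_{P\subset S'}f_P .$$
\end{lemma}

\begin{proof}
Let $\Q'$ consist of the members of $\Q$ not lying in $S$ or $S'$, and suppose it is nonempty. It suffices to find $P\in\Q'$ which meets the union of $S$, $S'$ and the other members of $\Q'$ in total length at most $8p$.
Integrating over the remaining new edges of $P$ then removes the factor $f_P$, and we conclude by induction.

Let $\alpha$ be the shortest path from $S$ to $S'$, empty if $S'$ is. Put $\hat S=S\cup\alpha\cup S'$. Recall that pairwise intersecting subtrees have a common point.

Suppose some member of $\Q'$ misses $\hat S$. Take $P$ farthest from $\hat S$. Every other member that meets $P$ contains the point of $P$ nearest to $\hat S$. So the overlaps have total length at most $2p$.

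Suppose all members meet $\hat S$, and some $P$ has $|P\cap\alpha|\le p$. Then $P\cap\hat S$ is an arc of length at most $5p$. Every overlap with another member meets this arc. So the total is at most $7p$.

Otherwise every member overlaps $\alpha$ in length greater than $p$, and none of these overlaps contains another. Take any $P$. A member that meets $P$ contains an endpoint of $P\cap\alpha$. These overlaps
contribute at most $4p$, and $S$ and $S'$ contribute at most $2p$ each.
\end{proof}

Taking $S$ to be a point shows that each finite product $\prod_{P\in\Q}f_P$ is a probability density. As $\Q$ increases, the marginal on each finite set of edges stabilizes. The limit is a probability measure $\mu$ on
labelings of the new edges. It does not depend on the choice of $T$.

\begin{lemma}\label{lemma:starmarginal}
Let $C$ be a star $C_\gamma$ or a single polygon. The marginal of $\mu$ on the new edges of $C$ has density $\prod f_P$, the product being over the active polygons in $C$.
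\end{lemma}

\begin{proof}
A polygon of $U$ not contained in $C$ meets $C$ in length at most $2p$. By (L3) we may choose its deleted edge outside $C$. The intersection $C\cap U$ is convex, hence connected if nonempty. Any deleted edge in it can be
bypassed along its own polygon, which lies in $C$. So $C\cap T$ is a closed subtree, and Lemma~\ref{lemma:marginal} applies.
\end{proof}

\subsection{Conclusion of the theorem}

Take the layers of Proposition~\ref{proposition:layers}. Each group $\Phi$ is quasiconvex, so by (F2) it and its finite index subgroups are separable in $H$. The elements $h\in H$ with $hU$ within distance $(K+2)n$ of $U$ form finitely many double cosets of $\Phi$.
So there is a finite index normal subgroup $H_1$ such that, for each layer, every $h\in H_1-\Phi$ moves $U$ a distance greater than $(K+2)n$ from itself. The same then holds for all translates of the layers.

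Let $(U_j,\Gamma_j,\Phi_j)$, for $1\le j\le J$, represent the $H_1$-orbits of these translates. Put $E_j=H_1\Gamma_j$. We label $X$ in stages $j=J,J-1,\dots,1$. The new edges at stage $j$ are those of
$$E_j-(E_1\cup\dots\cup E_{j-1}).$$
A polygon is active at stage $j$ if $j$ is the least index for which it has an edge in $E_j$. By (L1), it then lies in a unique $H_1$-translate of $U_j$. Its edges in $E_j$ are new, and its other edges were labeled at earlier stages.
So each translate is in the situation of Section~\ref{subsection:onelayer}, and a polygon becomes completely labeled at the stage when it is active. Each star $C_\gamma$ meets at most one of the translates.

At any time between stages, define
$$\Psi_\gamma=\int1_{\mathrm{short}}\prod_P f_P .$$
The product is over the polygons of $C_\gamma$ that are not yet completely labeled. The integral is over the unlabeled edges of $C_\gamma$. By Lemma~\ref{lemma:short}, $\Psi_\gamma$ is initially exponentially small.

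\begin{lemma}\label{lemma:stage}
Suppose the labeling before a stage is invariant under a finite index subgroup of $H$. Then the new edges can be labeled, invariantly under a finite index subgroup, so that all active polygons are valid and no $\Psi_\gamma$
is multiplied by more than $n$.
\end{lemma}

\begin{proof}
Let $H_2\le H_1$ be normal of finite index in $H$ and preserve the present labeling. Consider one translate $(U,\Gamma,\Phi)$, with its measure $\mu$, and choose $T$ to be $\Phi$-invariant.

By Lemma~\ref{lemma:starmarginal} and Lemma~\ref{lemma:density}(2), an active polygon is invalid with probability $O(1/n)$. By Lemma~\ref{lemma:starmarginal} again, the $\mu$-expectation of the new value of $\Psi_\gamma$
is its old value. So $\Psi_\gamma$ is multiplied by more than $n$ with probability at most $1/n$.

The set $C_\gamma\cap U$ is connected and has boundedly many edges, and a deleted edge can be bypassed by boundedly many edges of $T$. So there is a bounded $r_0$ such that each polygon of $U$ and each $C_\gamma\cap U$ has
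diameter at most $r_0$ in $T$, counting template edges. Let $\xi_v$ be the labeling of the new edges in the ball of radius $r_0$ about $v\in T$.

Each factor $f_P$ depends only on this ball or only on one component of $T-v$. This gives hypothesis (1) of Lemma~\ref{lemma:local}. Balls which are far enough apart lie in disjoint closed subtrees.
So Lemma~\ref{lemma:marginal} gives hypothesis (2), with a bounded $r$. Let $B_v$ be the event that some active polygon through $v$ is invalid, or that $\Psi_\gamma$ is multiplied by more than $n$ for some $\gamma$ with $v\in C_\gamma$.
It depends only on $\xi_v$, and has probability $O(1/n)$.

For large $n$, Lemma~\ref{lemma:local} applies to the action of $\Phi\cap H_2$. Adjacent states agree on their common edges. So we obtain a labeling of the new edges of $U$ which avoids all $B_v$, and which is invariant under a finite index
subgroup $\Phi'\le\Phi\cap H_2$.

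Do this for one translate in each of the finitely many $H_2$-orbits. By separability there is $H_3\le H_2$, normal of finite index in $H$, with $H_3\cap\Phi\le\Phi'$ for each of them. Use elements of $H_2$ to transport these labelings to one
translate in each $H_3$-orbit, and extend $H_3$-equivariantly.
\end{proof}

Run all the stages. The number $\Psi_\gamma$ changes only when an edge of $C_\gamma$ is labeled. This happens a bounded number of times, however large $J$ may be. So at the end
$$\Psi_\gamma\le n^{O(1)}(2k-1)^{-n/4}<1 .$$
But at the end $\Psi_\gamma$ is the indicator that $C_\gamma$ is short. So every polygon reads a relator, and no $\gamma$ is shortened by more than $n$ in $G$.

The labeling is invariant under a finite index subgroup $H'$ of $H$. It defines a homomorphism $H'\to G$, and an equivariant map from the 1-skeleton of $X$ to the Cayley graph. Edges have length at most $p<n/4$, so the image of a geodesic segment
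of length at most $Kn$ is a $(1,2n)$-quasigeodesic. By the choice of $K$, the map is a quasi-isometric embedding. So the homomorphism has finite kernel and quasiconvex image. By residual finiteness it is injective on a
finite index subgroup. This proves the Embedding Theorem. \qed

\section{The obstruction}\label{section:obstruction}

The group $\Delta(m,3)$ is a parabolic subgroup of $\Delta(m,d)$ for $d\ge3$, and of $\Square(m,d)$ for $d\ge4$. So we need only treat $\Delta(m,3)$ and $\Square(m,3)$. Let $\S$ be as in Example~\ref{example:superideal}.
Each edge of $\S$ lies in three polygons in the simplex case, and in four in the cube case.

An embedding will give a cochain on $\S$ for each relator cell. We show that the geometry of $\S$ forces these cochains to crowd together, and that small cancellation limits the crowding.

\subsection{Minimal cochains}

Cochains on $\S$ are finitely supported, with coefficients in $\Z/2$. We identify them with their supports.

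\begin{lemma}\label{lemma:isoperimetric}
There is $\kappa=\kappa(m)$ such that every 2-dimensional coboundary $z$ equals $\delta t$ for some $t$ with $|t|\le\kappa|z|$. In the simplex case we can take $\kappa=1+4/(m-6)$.
\end{lemma}

\begin{proof}
Let $\D$ be the tiling of $\H^3$ with its superideal vertices added. It is a simply connected complex of tetrahedra or cubes. Each vertex link is the triangulation of the plane with $m$ triangles at every vertex.
The edges and 2-cells of $\D$ are dual to the polygons and edges of $\S$. So $z$ is an edge-disjoint union of embedded loops in $\D$, and it suffices to fill each loop.

In the simplex case $\D$ is $m$-systolic. A loop of length $L$ therefore bounds a triangulated disk whose interior vertices have degree at least $m$ \cite[Section 1]{JS}. If there are $I$ interior vertices, there are $L-2+2I$ triangles.
Counting corners gives $3(L-2+2I)\ge mI+L$, so $I\le2L/(m-6)$, as required.

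In the cube case the links are flag and have no induced 4-cycles. So $\D$ is a hyperbolic CAT(0) cube complex \cite[4.2.C]{Gromov87}, and satisfies a linear isoperimetric inequality.
\end{proof}

A 2-cochain $a$ is \emph{minimal} if $|a+\delta t|\ge|a|$ for all $t$. Equivalently, $|a\cap\delta t|\le|\delta t\setminus a|$ for all $t$. A subset of a minimal cochain is minimal. In the simplex case, taking $t$ to be one edge shows that each
edge lies in at most one polygon of $a$.

Say that two polygons are at distance $1$ if they share an edge, and use the resulting path metric. Fix an integer $\rho\ge1$. Put $\beta=1+\rho/3$ in the simplex case and $\beta=(1+\rho)/4$ in the cube case.

\begin{lemma}\label{lemma:crowd}
Let $a_i$ be finitely many minimal cochains whose sum is a coboundary. For a polygon $Q$, let $w_i(Q)$ be the number of polygons of $a_i$ within distance $\rho$ of $Q$. Then
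$$\sum_Q\Big(\sum_iw_i(Q)-\max_iw_i(Q)\Big)\ge\frac12\Big(1-\frac\kappa\beta\Big)\sum_i|a_i| .$$
\end{lemma}

\begin{proof}
Let $B$ be the left side, and put $A=\sum|a_i|$. For each $Q$, choose an index $i(Q)$ attaining the maximum. Let $a_i'$ consist of those $P\in a_i$ such that $i(Q)=i$ for all $Q$ within distance $\rho$ of $P$.
Then $\sum|a_i\setminus a_i'|\le B$, and the $\rho$-neighborhoods $N_i$ of the $a_i'$ are disjoint. Write
$$z=\sum a_i=\sum a_i'+b,\qquad |b|\le B,$$
and choose $t$ with $\delta t=z$ and $|t|\le\kappa A$.

For $j\ge1$, let $t_i^j$ consist of the edges of $t$ lying in a polygon at distance less than $j$ from $a_i'$. Put $t^j=\bigcup_it_i^j$. There are at least $A-2B$ polygons in the sets $a_i'\setminus b$. Each belongs to $z$, and so contains an edge of $t^1$.
Thus $|t^1|\ge A-2B$ in the simplex case, and $|t^1|\ge(A-2B)/4$ in the cube case.

Now let $1\le j\le\rho$. Every polygon containing an edge of $t_i^j$ lies in $N_i$. Also $a_i'\setminus b\subset\delta t_i^j$. By minimality $|\delta t_i^j\setminus a_i'|\ge|a_i'\setminus b|$. So at least $|a_i'|-|b\cap N_i|$ polygons of $\delta t_i^j$ lie outside $a_i'\cup b$.
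Such a polygon is not in $z$, so it contains an edge of $t\setminus t_i^j$. That edge lies in $t^{j+1}\setminus t^j$, because the $N_i$ are disjoint.

Summing over $i$, we find at least $A-2B$ polygons with an edge in $t^{j+1}\setminus t^j$. So this set has at least $(A-2B)/3$ edges in the simplex case, and $(A-2B)/4$ in the cube case. Summing over $j$ gives
$\kappa A\ge|t|\ge\beta(A-2B)$.
\end{proof}

\subsection{Conclusion of the theorem}

Let $G$ be as in the Obstruction Theorem, and let $\K$ be the universal cover of its presentation complex. We may assume that $p<n/12$, since otherwise there is nothing to prove. Then $G$ is torsion-free and $\K$ is contractible.
By adding relators whose other letters are new generators, we may assume that every edge of $\K$ lies in a 2-cell. We call the 2-cells of $\K$ \emph{cells}.

\begin{lemma}\label{lemma:sparse}
For any finite set $\mathcal C$ of cells,
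$$\sum_{e}\big(\#\{c\in\mathcal C:e\subset c\}-1\big)_+\le4p\,|\mathcal C|,$$
where the sum is over the edges of $\K$.
\end{lemma}

\begin{proof}
Exhaust $\K$ by iterated stars of a vertex, and order the cells by their first appearance. A cell meets the previous star in an arc of length at most $2p$. It meets the other cells appearing at the same time only within distance $p$ of that arc.
So it shares at most $4p$ edges with earlier cells.
\end{proof}

Suppose a finite index subgroup $H$ of the reflection group embeds in $G$. Then $H$ acts freely on $\S$ and on $\K$, and there is an equivariant cellular map $f:\S\to\K$. Cochains supported on one edge or one cell of $\K$ pull back to finitely supported cochains.
For each cell $c$, choose a minimal cochain $a_c$ which differs from the pullback of $c$ by a coboundary, and do so equivariantly. Only finitely many orbits of cells have $a_c\ne\emptyset$. Put
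$$A=\sum_{c\bmod H}|a_c| .$$

We claim that $A>0$. The polygons dual to the edges at a vertex of $\D$ form a plane $\Pi$, on which a subgroup $\Lambda\le H$ acts cocompactly. The map $\Pi/\Lambda\to\K/\Lambda$ is a homotopy equivalence.
So the image of the mod $2$ fundamental class has nonzero coefficient on the orbit of some cell $c$. Since $\Pi$ is a locally finite cycle, this coefficient is $|a_c\cap\Pi|$ mod $2$. This proves the claim.

For each edge $e$ of $\K$, the sum $\sum_{c\supset e}a_c$ is a coboundary. So Lemma~\ref{lemma:crowd} applies to the cells containing $e$. Its left side is $\sum_QB(e,Q)$, where
$$B(e,Q)=\sum_{s\ge1}\big(\#\{c\supset e:w_c(Q)\ge s\}-1\big)_+ .$$
By Lemma~\ref{lemma:sparse}, $\sum_eB(e,Q)\le4p\sum_cw_c(Q)$ for each $Q$. Let $V$ be the number of polygons in a ball of radius $\rho$ in $\S$. Each cell has $n$ edges, so summing over $H$-orbits of pairs $(e,Q)$ in two ways gives
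$$\frac12\Big(1-\frac\kappa\beta\Big)nA\le\sum_{(e,Q)\bmod H}B(e,Q)\le4pVA .$$
Hence
\begin{equation}\label{equation:final}
\frac pn\ge\frac{1-\kappa/\beta}{8V}.
\end{equation}

In the simplex case with $m\ge30$, take $\rho=1$. Then $\kappa\le7/6$, $\beta=4/3$ and $V\le2m+1$, so \eqref{equation:final} gives $m\ge n/(131p)$. For the finitely many remaining $m\ge7$, and in the cube case, take $\rho$ so large that $\beta>\kappa$.
Then \eqref{equation:final} bounds $p/n$ below by a positive constant depending only on $m$. This proves the Obstruction Theorem, and with it the Superideal Threshold Theorem. \qed

\end{document}
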